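\documentclass{amsart}
\usepackage{amssymb}

\title[generic cohomology of non-Hermitian spaces]
{On the generic part of the mod $2$ cohomology of non-Hermitian locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\bA{\mathbb A}
\newcommand\bC{\mathbf C}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bR{\mathbf R}
\newcommand\bZ{\mathbf Z}
\newcommand\bT{\mathbb T}
\newcommand\bV{\mathbb V}
\newcommand\bW{\mathbb W}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
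\newcommand\cO{\mathcal O}
\newcommand\cZ{\mathcal Z}
\newcommand\Fl{\mathcal F\ell}
\newcommand\ov{\overline}
\newcommand\rb{\overline\rho}
\newcommand\ep{\varepsilon}
\newcommand\wH{\widehat H}
\newcommand\wG{\widehat G}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
For a family of compact congruence quotients of the symmetric spaces of $\Sp(a,b)$ and $\SO(2a,2b)$, we prove that the generic part of the mod $2$ cohomology lies in the middle degree, under hypotheses on the associated Galois representation. These manifolds are in general not Shimura varieties. We realize them in the real loci of unitary Shimura varieties, and compare complex conjugation with a Frobenius element at an inert prime.
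\end{abstract}

\maketitle

\section{Introduction}
\subsection{Vanishing without a complex structure}
Let $F\subset \bR$ be a totally real field different from $\bQ$. Put $\Gamma=\Gal(\ov\bQ/F)$, and let $c\in\Gamma$ be complex conjugation. Fix integers $a,b\geq 1$ and put $n=a+b$. Let $H$ be one of the following groups over $F$.
\begin{itemize}
\item[(O)] The special orthogonal group of a quadratic space $V_0$ of signature $(2a,2b)$ at the given real place.
\item[(Sp)] The unitary group of a hermitian space $V_0$ over a totally definite quaternion algebra $D$, of signature $(a,b)$ at the given real place.
\end{itemize}
In both cases $V_0$ is positive definite at the other real places. In case (Sp) we assume that $D$ is split by the composite of $F$ with an imaginary quadratic field. This holds, for example, if the finite places where $D$ ramifies are unramified over $\bQ$.

Let $\cD_H$ be the symmetric space of $\SO(2a,2b)$, resp.\ $\Sp(a,b)$. For a neat open compact subgroup $U\subset H(\bA_{F,f})$,
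\[
X_U=H(F)\backslash \cD_H\times H(\bA_{F,f})/U
\]
is a closed manifold of dimension $4ab$. The space $\cD_H$ is Hermitian only in case (O) with $\min(a,b)=1$.

For almost all places $v$, the standard representation embeds $H(F_v)$ in $\GL_{2n}(F_v)$, with $U_v=H(F_v)\cap\GL_{2n}(\cO_{F_v})$. Let $\cH_H$ be the tensor product of the spherical Hecke algebras $\bZ_2[U_v\backslash H(F_v)/U_v]$ over almost all such $v\nmid 2$. Let $T_{v,i}$, $0\leq i\leq 2n$, be the standard Hecke operators of $\GL_{2n}(F_v)$, and put $T^\vee_{v,i}(g)=T_{v,i}(g^{-1})$. We define
\[
P_v(X)=\sum_{i=0}^{2n}\,(T_{v,i}*T_{v,i}^\vee)|_{H(F_v)}\,X^{2n-i}\in\cH_H[X].
\]
Let $\fn$ be the kernel of a character $\lambda\colon \cH_H\to\ov\bF_2$. A continuous representation $\rb\colon\Gamma\to\GL_{2n}(\ov\bF_2)$ is \emph{attached to $\fn$} if $\rb(\Frob_v)$ has characteristic polynomial $\lambda(P_v)$ for almost all $v$. If $H$ is split at $v$, the roots of $\lambda(P_v)$ are $\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}$, where $(\alpha_i)$ is the Satake parameter (Remark \ref{Satake}).

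\begin{thm}\label{main}
Let $\rb$ be attached to $\fn$. Assume the following.
\begin{enumerate}
\item $\rb$ is \emph{generic}: there is an odd prime $p$, split completely in $F$, such that for every $v\mid p$ the representation $\rb$ is unramified at $v$ and $\rb(\Frob_v)$ has distinct eigenvalues.
\item $\rb$ is irreducible and is not induced from a proper subgroup.
\item $\rb(c)$ has $n$ Jordan blocks of size $2$.
\item If $ab$ is odd, $\rb$ preserves no nonzero quadratic form.
\end{enumerate}
Then $H^i(X_U,\bF_2)_{\fn}=0$ for every $i\neq 2ab$.
\end{thm}

There is no condition on the level, or on $\rb$, at the places above $2$.

\begin{cor}\label{torsion free}
Under the same assumptions, let $L$ be a $U$-stable lattice in a $2$-adic algebraic representation of $\Res_{F/\bQ}H$. Then $H^i(X_U,L)_{\fn}$ vanishes for $i\neq 2ab$ and is torsion-free for $i=2ab$. In particular, every class in $H^*(X_U,L/2^j)_{\fn}$ lifts to characteristic zero. If $U=U^2U_2$ with $U_2$ pro-$2$, the $2$-adically completed homology at $\fn$ lies in degree $2ab$ and is free over $\bZ_2[[U_2]]$.
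\end{cor}

Calegari--Emerton \cite{CE} and Calegari--Geraghty \cite{CG} predict this kind of concentration for all locally symmetric spaces and all coefficient primes. For unitary Shimura varieties it was proved by Caraiani--Scholze \cite{CS17,CS24} and, under a purely local hypothesis, by Koshikawa \cite{Kos}. Assumption (1) is the genericity condition of \cite{Kos} in characteristic $2$. These results were extended to other Shimura varieties in \cite{HL,DHKZ,YZ}. All the proofs apply $p$-adic geometry to the space itself, so they require it to be an algebraic variety. In a different direction, Chen \cite{Chen} proved an asymptotic statement, the $\bF_p$-Singer conjecture, for many real hyperbolic manifolds. It uses non-congruence covers. Theorem \ref{main} gives exact vanishing, in the full predicted range, for non-Hermitian groups of arbitrarily large real rank and for quaternionic hyperbolic manifolds of every dimension.

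The theorem falls short of the general prediction in several ways. The method works only for the coefficient prime $2$. Assumption (3), the strong residual oddness of Thorne \cite{Tho} at one real place, should be unnecessary. In case (O) one expects $\rb$ to be orthogonal, so there (4) amounts to asking that $ab$ be even. Finally, the existence of $\rb$ is part of the hypothesis; see \cite{Sch,TV} for constructions.

\begin{rem}
Let $\ov r_1,\ov r_2$ be the mod $2$ representations of two newforms, with images $\SL_2(\bF_4)$ and $\SL_2(\bF_{2^m})$, and with $\ov r_1(c)\neq1$. If $n$ is a power of $2$ and $m$ is large, Steinberg's tensor product theorem shows that $\ov r_1\otimes\Sym^{n-1}\ov r_2$ satisfies (1)--(3) over every Galois $F$ linearly disjoint from its splitting field. For suitable weights it is the reduction of a potentially automorphic orthogonal representation \cite{BLGGT}.
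\end{rem}

\subsection{Complex conjugation on unitary Shimura varieties}
In Section \ref{real} we attach to $H$ a CM field $E\supset F$ and a compact unitary Shimura variety $S_K$ of signature $(2a,2b)$ and dimension $d=4ab$. It has a model over $F$, and $X_U$ is a union of components of $S_K(\bR)$. The ideal $\fn$ determines a maximal ideal $\fm$ of the Hecke algebra of $S_K$. By \cite{Kos}, the cohomology of $S_K$ at $\fm$ is a lattice in degree $d$. Theorem \ref{main} will follow from the next result by Smith theory, applied to Hecke operators as in the work of Treumann--Venkatesh \cite{TV}.

\begin{thm}\label{conjugation}
Under the assumptions of Theorem \ref{main}, and for $K$ small enough at $2$, the Tate cohomology group $\wH^1(\langle c\rangle,H^d(S_K(\bC),\bZ_2)_{\fm})$ vanishes.
\end{thm}

The proof has three parts. We first show that the middle cohomology, with suitable coefficients, is
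\[
\wedge^k\rho\otimes_{\bT}N,\qquad k\in\{2a,2b\},
\]
up to a twist, where $\rho$ is the Galois representation over the Hecke algebra $\bT$ (Proposition \ref{lattice}). The representation $\wedge^k\rb$ is always reducible, so the Galois action alone cannot prove this. The missing endomorphisms come from the spectral action of Fargues--Scholze \cite{FS}.

Next we take a prime of $F$ which is inert in $E$. The eigenvalues of Frobenius on $\rho$ then come in pairs, and the products of $k/2$ pairs define a summand of $\wedge^k\rho$. We show that the non-basic Newton strata do not contribute to this summand (Proposition \ref{basic}). This is an analogue, at an inert prime, of the local vanishing theorem of \cite{Kos}. It is also an integral form of part of the work of Xiao--Zhu \cite{XZ}, from which we take the use of vector-valued invariant functions. It follows that the summand comes from the permutation module on the components of the basic locus.

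Finally, complex conjugation and Frobenius each define a semilinear involution of $N$. By assumption (3), the first one controls the Tate cohomology. We show that the two involutions are conjugate, so the permutation property passes from Frobenius to complex conjugation.

\section{Real points of unitary Shimura varieties}\label{real}
From now on $\rb$ is as in Theorem \ref{main}. Choose an imaginary quadratic field $E_0\subset\bC$ which is not contained in the Galois closure over $\bQ$ of the splitting field of $\rb$. In case (Sp) we also require that $E=FE_0$ splits $D$. This is possible by weak approximation. Put $\Gamma_E=\Gal(\ov\bQ/E)$. Then
\[
\rb(\Gamma_E)=\rb(\Gamma\setminus\Gamma_E)=\rb(\Gamma).
\]

In case (O), let $V=V_0\otimes_FE$ and let $J$ be its conjugation. In case (Sp), write $D=E\oplus Ej$ with $jx=\ov xj$ for $x\in E$, let $V$ be $V_0$ regarded as an $E$-vector space, and let $J$ be multiplication by $j$. In both cases $V$ has a natural hermitian form $h$, of signature $(2a,2b)$ at the given real place and definite at the others. The map $J$ is conjugate-linear, and
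\[
h(Jx,Jy)=\nu\,\ov{h(x,y)},\qquad J^2=\pm\nu
\]
for a totally positive $\nu\in F$. Let $G$ be the group over $\bQ$ of similitudes of $h$ with rational multiplier, and let $\theta$ be the involution $g\mapsto JgJ^{-1}$. Then $H$ is the identity component of the fixed subgroup of $\theta$ in the unitary group $\mathrm U(V)$.

Let $K=\prod K_p\subset G(\bA_f)$ be neat and $\theta$-stable, with $K_2$ pro-$2$. Until Section \ref{end} we take $U=K\cap H(\bA_{F,f})$. The Shimura variety $S_K$ is projective of dimension $d=4ab$, with reflex field $E$, and
\[
S_K(\bC)=G(\bQ)\backslash\cD\times G(\bA_f)/K,
\]
where $\cD$ is the space of maximal negative subspaces of $V\otimes_E\bC$. As $\dim V$ is even, $S_K$ is the moduli space of \cite{Kot}. The finite group $\cZ=Z_G(\bQ)\backslash Z_G(\bA_f)/(K\cap Z_G(\bA_f))$ acts on it.

We call a prime \emph{good} if it lies outside a fixed large finite set. In particular, a good prime $p$ is odd and unramified in $E$, the element $\nu$ is a unit at $p$, and $K_p$ is the stabilizer of a self-dual $J$-stable lattice.

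\begin{lem}\label{model}
The varieties $S_K$ descend compatibly to $F$, in such a way that $c$ acts on $S_K(\bC)$ by $[x,g]\mapsto[Jx,\theta(g)]$. At a good prime, the smooth projective integral model and its basic locus descend as well. The manifold $X_U$ is a union of connected components of $S_K(\bR)$.
\end{lem}

\begin{proof}
On the moduli problem, consider
\[
(A,\iota,\lambda_A,\eta_A)\longmapsto(A,\ \iota\circ c,\ \lambda_A\circ\iota(\nu)^{-1},\ \eta_A\circ J).
\]
This conjugates the determinant condition, so it is an automorphism of $S_K$ covering the conjugation of $E$. The quasi-isogeny $\iota(\pm\nu)$ shows that its square is the identity. It is defined integrally at good primes and preserves the basic locus. The formula on complex points follows by transporting the complex structure along $J$. (For such models in general, see \cite{Gue}.)

The fixed locus of $J$ in $\cD$ is $\cD_H$. So $X_U\to S_K(\bR)$ is a local diffeomorphism with compact source, and it remains to prove that it is injective. Suppose that $\delta\in G(\bQ)$ carries $(x,gK)$ to $(x',g'K)$, with $x,x'\in\cD_H$ and $g,g'\in H(\bA_{F,f})$. Then so does $\theta(\delta)$, and neatness gives $\theta(\delta)=\delta$. The multiplier of $\delta$ is a positive rational number and an adelic unit, hence is $1$. In case (O), neatness also gives $\det\delta=1$. Thus $\delta\in H(F)$.
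\end{proof}

A continuous representation $L$ of $K_2\rtimes\langle\theta\rangle$ defines a local system on the model over $F$. So $\Gamma$ acts on $H^*(S_{K,\ov\bQ},L)$, and the elements of $\Gamma\setminus\Gamma_E$ conjugate Hecke operators by $\theta$.

Let $\cH$ be the tensor product of the spherical Hecke algebras over $\bZ_2$ of the groups $\mathrm U(V)(F_v)\cong\GL_{2n}(F_v)$, where $v$ runs over the places above good primes split in $E_0$. We have $\theta(T_{v,i})=T_{v,i}^\vee$. The fixed points of $\theta$ on $\GL_{2n}(F_v)/\GL_{2n}(\cO_{F_v})$ are the self-dual lattices, and these form the set $H(F_v)/U_v$. Hence restriction of functions is a ring homomorphism $\Br\colon\cH^\theta\to\cH_H/2$, the Brauer homomorphism of \cite{TV}. It kills the elements $T+\theta(T)$. Therefore
\[
\Nm\colon\cH\to\cH_H/2,\qquad T\mapsto\Br(T\theta(T))
\]
is a ring homomorphism with $\Nm\circ\,\theta=\Nm$. Let $\fm$ be the kernel of $\lambda\circ\Nm$. It is stable under $\theta$. By the definition of $P_v$, the representation $\rb|_{\Gamma_E}$ is attached to $\fm$ in the usual sense. Here the signs and the powers of $p$ in the Hecke polynomial disappear modulo $2$, and $P_v$ is palindromic modulo $2$, so normalizations do not matter.

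\begin{rem}\label{Satake}
If $H$ is split at $v$, take a $\theta$-stable Borel pair of $\GL_{2n}$. Counting fixed points modulo $2$ shows that the Satake transform turns $\Br$ into restriction to the $\theta$-fixed cocharacters. It therefore turns $\Nm$ into the map induced by $1+\theta$ on cocharacters. This gives the description of the roots of $\lambda(P_v)$ in the introduction, which we will not use.
\end{rem}

\begin{lem}\label{concentration}
Let $L$ be a $K_2$-stable lattice in a $2$-adic algebraic representation of $G$. Then $H^i(S_{K,\ov\bQ},L)_{\fm}$ is zero for $i\neq d$ and torsion-free for $i=d$.
\end{lem}

\begin{proof}
By Chebotarev's theorem, we may take the prime $p$ in assumption (1) to be good and split in $E_0$. Theorem 1.4 of \cite{Kos} concerns a compact unitary Shimura variety of PEL type and a prime $p$ split completely in $E$. It says that the mod $\ell$ cohomology lies in degree $d$ after localizing at an unramified parameter at $p$ in which, at each place above $p$, no two eigenvalues have ratio $p$. Here $p\equiv1\pmod 2$, so it applies. Since $K_2$ is pro-$2$, the local system $L/2$ is a successive extension of constant sheaves, and the lemma follows.
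\end{proof}

\begin{lem}\label{Smith}
If $\wH^1(\langle c\rangle,H^d(S_K(\bC),\bZ_2)_{\fm})=0$, then $H^i(X_U,\bF_2)_{\fn}=0$ for all odd $i$.
\end{lem}

\begin{proof}
By the localization theorem, restriction to the fixed locus gives
\begin{equation}\label{localization}
\wH^1(\langle c\rangle,R\Gamma(S_K(\bC),\bZ_2))\cong\bigoplus_{i\text{ odd}}H^i(S_K(\bR),\bF_2).
\end{equation}
For an equivariant finite covering of $S_K(\bC)$, the preimage of $S_K(\bR)$ is the disjoint union of the fixed locus and an open and closed subset on which $c$ acts freely. The latter has no Tate cohomology. So \eqref{localization} is compatible with equivariant finite \'etale correspondences, acting on the right through their fixed loci. It follows that $T\in\cH^\theta$ preserves the summand given by $X_U$, and acts there by $\Br(T)$.

Choose $T\in\cH\setminus\fm$ which lies in every other maximal ideal in the support of $H^*(S_K(\bC),\bZ_2)$. By the hypothesis, Lemma \ref{concentration} and the evenness of $d$, the operator $T\theta(T)$ is nilpotent on $\wH^i(\langle c\rangle,H^j(S_K(\bC),\bZ_2))$ whenever $i+j$ is odd. So it is nilpotent on both sides of \eqref{localization}. But $\Nm(T)$ is invertible on $H^*(X_U,\bF_2)_{\fn}$.
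\end{proof}

\section{Galois representations and the spectral action}
This section collects the results that we quote. Fix $\ov\bQ_2\cong\bC$, and let $\ep$ be the $2$-adic cyclotomic character. Let $\cO$ be the ring of integers of a finite extension of $\bQ_2$, with residue field $\bF$. We enlarge $\cO$ whenever necessary, for instance to contain the square root of an auxiliary prime.

The dual group $\wG$ is a product of $\mathbb G_m$ and copies of $\GL_{2n}$ indexed by the real places of $F$. Let $W$ be the standard representation of the factor indexed by the given place, or its dual. Whatever the sign conventions, the minuscule representation governing the cohomology of $S_K$ has the form
\[
V_\mu=\wedge^kW\otimes\chi
\]
for a $\Gamma_E$-invariant character $\chi$ of $\wG$. We have $k=2a$ for one choice of $W$ and $k=2b$ for the other. \emph{If $ab$ is even, we choose $W$ so that $4$ divides $k$.}

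The character $\chi$ is a central cocharacter of $G$ over $E$, and so gives a homomorphism $\Res_{E/\bQ}\mathbb G_m\to Z_G$. By class field theory we obtain $z\colon\Gamma_E\to\cZ$. Any homomorphism between these tori commutes with complex conjugation, so $z(cgc)=\theta(z(g))$. Put
\[
\psi(g)=\ep(g)^{k(2n-1)/2}z(g)\in\cO[\cZ]^\times\qquad(g\in\Gamma_E).
\]

\begin{thm}[\cite{Shin,CH,BC}]\label{Galois}
Let $\pi$ be an automorphic representation of $G$ of level $K$, cohomological for an irreducible algebraic representation $\xi$ of $G/Z_G$. There is a semisimple representation $\rho_\pi\colon\Gamma_E\to\GL_{2n}(\ov\bQ_2)$ with the following properties.
\begin{enumerate}
\item At a place above a good prime, $\rho_\pi$ is unramified and corresponds to $(W\circ\varphi_\pi)\otimes|\cdot|^{(1-2n)/2}$, where $\varphi_\pi$ is the unramified parameter of $\pi$.
\item It is Hodge--Tate above $2$. Up to a shift and a sign, its weights are the coordinates of the infinitesimal character of $\xi$.
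\item If $\rho_\pi$ is irreducible, it has a perfect \emph{symmetric} pairing with
\[
(\rho_\pi(g)x,\rho_\pi(cgc)y)=\ep(g)^{1-2n}(x,y).
\]
\end{enumerate}
\end{thm}

By (1), $V_\mu\circ\varphi_\pi$ corresponds to $\wedge^k\rho_\pi\otimes\psi$, where $\cZ$ acts through the central character of $\pi$.

Now let $p$ be a good prime. Fix $\ov\bQ\to\ov\bQ_p$, inducing a place $w$ of $E$. Let $\Bun_G$ be the stack of $G_{\bQ_p}$-bundles on the Fargues--Fontaine curve, let $i^1$ be the inclusion of the stratum of the trivial bundle, and let $T_Y$ be the Hecke operator attached to a representation $Y$ of $\wG$. For $A\in D_{\text{\'et}}(\Bun_G,\cO/2^j)$, put
\[
C_Y(A)=R\Gamma(K_p,i^{1*}T_YA).
\]
The spherical Hecke algebra $\cH_p$ of $G(\bQ_p)$ acts on it. For $Y=V_\mu$, it is the cohomology of the pullback of $A[d](d/2)$ to $[\Fl/K_p]$, where $\Fl$ is the target of the Hodge--Tate period map $\pi_{HT}$.

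\begin{thm}[\cite{Zha}, {\cite[Section 8]{DHKZ}}]\label{Igusa}
Let $L$ be a finite smooth $(\cO/2^j)[K_2]$-module. There is an object $\cF_L$ on $\Bun_G$, functorial in $L$ and acted on by the Hecke operators away from $2p$, whose pullback to $\Fl$ is $R\pi_{HT*}L$, compatibly with the actions of $G(\bQ_p)$ and of the Weil group $W_{E_w}$. In particular,
\[
C_{V_\mu}(\cF_L)\cong R\Gamma(S_{K,\ov\bQ},L)[d](d/2)
\]
equivariantly for Hecke operators and $W_{E_w}$.
\end{thm}

The object $\cF_L$ is the direct image of $L$ from the Igusa stack. Since $\pi_1(\wG)$ is torsion-free, the spectral action of \cite[Theorem X.0.1]{FS} exists with coefficients in $\cO$. For $\gamma\in W_{\bQ_p}$, evaluation at $\gamma$ maps the space of $L$-parameters to the coset $\wG\gamma$ of the $L$-group. Pulling back along this map gives the following.

\begin{thm}[{\cite[Theorems X.0.1 and I.9.6]{FS}}]\label{spectral}
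Every $\wG$-equivariant morphism $Y\to Y'$ of trivial vector bundles on $\wG\gamma$ induces a natural transformation $C_Y\to C_{Y'}$, compatibly with sums and composition. Moreover:
\begin{enumerate}
\item An invariant function $f$ acts through the element of $\cH_p$ whose eigenvalue on an unramified representation $\pi$ is $f(\varphi_\pi(\gamma))$.
\item If $\gamma^m\in W_{E_w}$, the tautological endomorphism $(g\gamma)^m$ of $V_\mu$ induces the action of $\gamma^m$.
\end{enumerate}
\end{thm}

We apply these operators to cohomology with coefficients in a lattice by passing to the limit over $j$. The Cayley--Hamilton theorem on $V_\mu$ then gives the Eichler--Shimura relation; cf.\ \cite{Kos2,DHKZ}.

\section{The lattice in the middle cohomology}\label{middle}
Replace $\fm$ by a maximal ideal of $\cH\otimes\cO$ above it, with residue field $\bF$. It is again $\theta$-stable. The possible choices correspond to Frobenius twists of $\rb$, which all satisfy our assumptions. Put
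\[
M(L)=H^d(S_{K,\ov\bQ},L)(d/2)_{\fm}.
\]
By Lemma \ref{concentration}, we have $M(L/L')=M(L)/M(L')$ for lattices $L'\subset L$. If $\pi$ contributes to $M(L)[1/2]$, then $\rho_\pi$ reduces to $\rb|_{\Gamma_E}$, so it is irreducible and not induced.

\begin{lem}\label{weight}
There is an irreducible representation $\xi$ of $G/Z_G$, independent of $K$, such that $\rho_\pi$ has Zariski dense image in $\GL_{2n}$ for every $\pi$ that contributes at $\fm$ to the cohomology of $\xi$ or of $\xi\circ\theta$.
\end{lem}

\begin{proof}
Let $\cG$ be the identity component of the Zariski closure of the image. As $\rho_\pi$ is irreducible and not induced, its restriction to $\cG$ is isotypic. The Hodge--Tate cocharacters lie in $\cG$ and have distinct weights, so this restriction is irreducible. The determinant has infinite order by Theorem \ref{Galois}(3), so $\cG$ contains the scalars.

There are finitely many conjugacy classes of irreducible connected semisimple subgroups of $\SL_{2n}$, and the proper ones have rank less than $2n-1$. Hence, if $\cG\neq\GL_{2n}$, the differences of the Hodge--Tate weights satisfy one of finitely many nontrivial linear relations, depending only on $n$. Choose $\xi$ so that $\xi$ and $\xi\circ\theta$ avoid them.
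\end{proof}

Let $L$ be a $K_2$-stable lattice in $\xi\oplus(\xi\circ\theta)$, and assume that $M(L)\neq0$. Let $\bT$ be the image of $\cH\otimes\cO$ in $\End(M(L))$. It is a reduced local finite flat $\cO$-algebra, and it does not depend on $L$. By Carayol's theorem \cite{Car}, the $\rho_\pi$ come from a representation
\[
\rho\colon\Gamma_E\to\GL(\bW)
\]
on a free $\bT$-module of rank $2n$, determined by its trace. Put $\bV=\wedge^k\bW$.

\begin{prop}\label{lattice}
There is a $\bT[\cZ]$-module $N(L)$, functorial for inclusions of lattices, such that
\[
M(L)\cong\bV\otimes_{\bT}N(L),
\]
with $g\in\Gamma_E$ acting as $\wedge^k\rho(g)\otimes\psi(g)$.
\end{prop}

\begin{proof}
In this proof we twist the Galois action on $M(L)$ by $\psi^{-1}$.

We first work in characteristic zero, following Nekov\'a\v r \cite{Nek}. Let $x\colon\bT\to\ov\bQ_2$ be a point, and let $M_x$ and $\rho_x$ be the specializations. By the Eichler--Shimura relation at places of degree one and Chebotarev's theorem, the action of any $g\in\Gamma_E$ on $M_x$ is killed by the characteristic polynomial of $\wedge^k\rho_x(g)$. The same then holds for the Zariski closure $\cG$ of $\Gamma_E$ in $\GL_{2n}\times\GL(M_x)$. So the kernel $\cG_u$ of the surjection $\cG\to\GL_{2n}$ is unipotent. Choose a Levi subgroup $\GL_{2n}\subset\cG$, with maximal torus $T$. Every weight of $T$ on $M_x$ is a weight of $\wedge^k$. Hence $M_x$ is a multiple of $\wedge^k$ as a representation of $\GL_{2n}$, and the weights of $\End(M_x)$ lie in the root lattice. If $\cG_u\neq1$, it therefore contains an element $u\neq1$ commuting with $T$. For general $t\in T$, the element $tu$ is not semisimple on $M_x$ but is killed by a polynomial with distinct roots. This is absurd, so $M_x$ is a multiple of $\wedge^k\rho_x$.

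Consequently $\End_{\bT}(\bV)[1/2]$, which is spanned over $\bT[1/2]$ by $\wedge^k\rho(\Gamma_E)$, acts on $M(L)[1/2]$. Let $\cA\subset\End_{\bT}(\bV)$ be the $\bT$-subalgebra preserving $M(L)$. By Morita equivalence, it is enough to prove that $\cA=\End_{\bT}(\bV)$.

Every nonempty open subset of $\Gamma_E$ has Zariski dense image under each $\rho_x$. So there is a good place $w$ of degree one such that $\rb(\Frob_w)$ and all the $\wedge^k\rho_x(\Frob_w)$ have distinct eigenvalues. Then $\bW$ is a sum of eigenlines of $\rho(\Frob_w)$. This gives rank one idempotents $e_I\in\End_{\bT}(\bV)$, indexed by the subsets $I\subset\{1,\dots,2n\}$ of size $k$. Let $\alpha_i\in\bT^\times$ be the eigenvalues, normalized as Satake parameters.

Let $f\in\bZ[X_1,\dots,X_k]$ be symmetric. For $\Phi\in\GL(W)$, substitute for $X_j$ the action of $\Phi$ on the $j$-th factor of $W^{\otimes k}$. This defines an equivariant endomorphism $S_f$ of the trivial bundle $\wedge^kW$ on $\GL(W)$. By Theorem \ref{spectral} with $\gamma=\Frob_w$, it acts on $M(L)$. By Lagrange interpolation, the product of $S_f$ with the discriminant of $\wedge^k\Phi$ is a polynomial in $\wedge^k\Phi$ with invariant coefficients. This discriminant is nonzero at each $x$. Hence $S_f$ acts as
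\[
\sum_If((\alpha_i)_{i\in I})\,e_I,
\]
and this element lies in $\cA$. The $\alpha_i$ are distinct modulo $\fm$, so symmetric polynomials separate the sets $I$ modulo $\fm$. Therefore $e_I\in\cA$ for all $I$.

Let $\ov\cA$ be the image of $\cA\otimes_{\bT}\ov\bF$ in $\End(\wedge^k\ov\bF{}^{2n})$. It contains $\wedge^k$ of a maximal torus of $\GL_{2n}(\ov\bF)$, and of all the conjugates of this torus under $\rb(\Gamma_E)$. These tori generate a connected group normalized by $\rb(\Gamma_E)$. Its standard representation is multiplicity-free, and is isotypic by Clifford's theorem and assumption (2). So the group is irreducible and contains a maximal torus, and hence is $\GL_{2n}$. Since $\wedge^k$ is irreducible for $\GL_{2n}$, the algebra $\ov\cA$ is the full matrix algebra. Nakayama's lemma finishes the proof.
\end{proof}

\section{The basic locus at an inert prime}
Let $\cB$ be the $\bZ$-scheme of invertible $2n\times2n$ matrices $B$, regarded as tensors in $W\otimes W$ with the natural action of $\GL(W)$. Put $\Phi=-B(B^t)^{-1}$. The characteristic polynomial of $\Phi$ is $\det(XB^t+B)/\det B$, which is palindromic. Let $R$ be the ring generated by its coefficients, and let $\Delta\in R$ be its discriminant.

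At a geometric point where $\Delta\neq0$, there is a basis of eigenvectors $w_{\pm i}$, $1\leq i\leq n$, with eigenvalues $\alpha_i^{\pm1}$. Let $e$ be the projector of $\wedge^kW$ which fixes the monomials
\[
\bigwedge_{i\in I}(w_i\wedge w_{-i}),\qquad I\subset\{1,\dots,n\},\quad |I|=k/2,
\]
and kills the other monomials. Its rank is $r=\binom n{k/2}$. Write the characteristic polynomial of $\wedge^k\Phi$ as $(X-1)^rQ(X)$, with $Q\in R[X]$. Then $Q(1)$ is not identically zero, and
\begin{equation}\label{Q}
Q(\wedge^k\Phi)=Q(1)\,e.
\end{equation}

\begin{lem}\label{invariants}
For some $m$, the endomorphism $\Delta^me$ is a finite sum of terms $\omega\otimes\omega^\vee$, where $\omega\colon\cB\to\wedge^kW$ and $\omega^\vee\colon\cB\to\wedge^kW^\vee$ are equivariant morphisms over $\bZ$.
\end{lem}

\begin{proof}
We compute at a general point of characteristic zero. Since $\Phi$ preserves $B$, we have $B=\sum_i(x_i\,w_i\otimes w_{-i}+x_{-i}\,w_{-i}\otimes w_i)$, with $\alpha_i=-x_i/x_{-i}$. Put $t_i=\alpha_i+\alpha_i^{-1}$ and
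\[
y_i=(x_i-x_{-i})\,w_i\wedge w_{-i},\qquad y_i^\vee=(x_i^{-1}-x_{-i}^{-1})\,w_i^\vee\wedge w_{-i}^\vee.
\]
The pairing of $y_i$ with $y_i^\vee$ is $t_i+2$. Thus
\[
e=\sum_I\prod_{i\in I}(t_i+2)^{-1}\Big(\bigwedge_{i\in I}y_i\Big)\otimes\Big(\bigwedge_{i\in I}y_i^\vee\Big).
\]
For $0\leq j<n$, the element $\omega_j=\sum_it_i^jy_i$ is the image of $(\Phi+\Phi^{-1})^jB$ in $\wedge^2W$. So it is an equivariant morphism over $\bZ$. The same holds for $\omega_j^\vee=\sum_it_i^jy_i^\vee$, using $(B^t)^{-1}$. Solve the Vandermonde systems for $y_i$ and $y_i^\vee$, and substitute in the formula for $e$. We obtain a combination of products of the $\omega_j$ and the $\omega_j^\vee$. The coefficients are symmetric in the $t_i$, and their denominators are products of factors $t_i+2$ and $t_i-t_j$. These factors divide $\Delta$, and $R=\bZ[t_1,\dots,t_n]^{S_n}$. So the coefficients lie in $R[\Delta^{-1}]$.
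\end{proof}

Let $v$ be a place of $F$ of degree one, above a good prime $q$ and inert in $E$. Let $\gamma\in W_{\bQ_q}\subset\Gamma$ be a Frobenius element at $v$. It acts on the factor $\GL(W)$ of $\wG$ by $g\mapsto J_0(g^t)^{-1}J_0^{-1}$, with $J_0$ antisymmetric. So $g\gamma\mapsto gJ_0$ is an equivariant map $\wG\gamma\to\cB$, under which $\Phi$ is the action of $(g\gamma)^2$ on $W$. By Theorem \ref{spectral}, the ring $R$ acts on cohomology through $\cH_q$. The endomorphism $\wedge^k\Phi$ acts by an operator $\Phi_k$, which is $\gamma^2$ times a unit of $\cH_q$.

Let $Z\subset S_{K,\ov\bF_q}$ be the basic locus, and put
\[
P(L)=H^d_Z(S_{K,\ov\bF_q},L)(d/2)_{\fm}.
\]
Cohomology with supports in $Z$ is the compactly supported cohomology of the tube of $Z$. So $\cH_q$ acts on $P(L)$. If $\theta$ acts on $L$, then $\gamma$ acts on $P(L)$ and normalizes the action of $\cH_q$.

\begin{prop}\label{basic}
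There are idempotents $e$ on $P(L)$ and $M(L)$, functorial in $L$ and commuting with $\cH_q$ and $\gamma^2$, such that:
\begin{enumerate}
\item on the summand where $\Delta$ acts invertibly, $Q(\Phi_k)=Q(1)e$;
\item the natural map induces an isomorphism $eP(L)\cong eM(L)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $L$ is finite. Let $j$ be the inclusion of the basic locus of $\Bun_G$, and let $i$ be the inclusion of its complement. The Newton stratification pulled back by $\pi_{HT}$ and the one pulled back from the special fiber agree on points of rank one; see \cite{CS17} and \cite[Section 6]{Kos}. The integral model is smooth and proper. Hence, by Theorem \ref{Igusa}, the functor $C_{V_\mu}$ takes the triangle $j_!j^*\cF_L\to\cF_L\to i_*i^*\cF_L$ to the triangle
\[
R\Gamma_Z(S_{K,\ov\bF_q},L)\to R\Gamma(S_{K,\ov\bF_q},L)\to R\Gamma(S_{K,\ov\bF_q}\setminus Z,L),
\]
up to the shift and twist $[d](d/2)$.

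By Lemma \ref{invariants} and Theorem \ref{spectral}, $\Delta^me$ acts on the associated long exact sequence, whose terms are finite. Define $e$ to be $\Delta^{-m}$ times this operator on the summand where $\Delta$ is invertible, and zero on the summand where $\Delta$ is nilpotent. This is an idempotent, and (1) follows from \eqref{Q}.

Lemma \ref{invariants} also shows that $\Delta^me$, as an endomorphism of $C_{V_\mu}$, factors through a sum of copies of $C_\chi$. The functor $T_\chi$ is pullback along a central modification of bundles, and this preserves the basic locus. So $C_\chi(i_*i^*\cF_L)=0$. Thus $e$ kills the cohomology of $S_{K,\ov\bF_q}\setminus Z$ in all degrees, which proves (2).
\end{proof}

\begin{lem}\label{components}
The functor $P$ is exact. Moreover, $P(\cO/4)$ is the localization at $\fm$ of the free $\cO/4$-module on the set $\Irr(Z)$ of components of $Z$ of dimension $d/2$. The group $\cZ$ and the element $\gamma$ act by permuting this set.
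\end{lem}

\begin{proof}
The dimension formula for Newton strata \cite{Ham} gives $\dim Z\leq d/2$. By purity, $H^d_Z(S_{K,\ov\bF_q},L)(d/2)$ is the direct sum, over $\Irr(Z)$, of the sections of $L$ at the generic points. By the uniformization theorem \cite[Theorem 6.30]{RZ}, $Z$ is a union of quotients of a reduced Rapoport--Zink space, on which $L$ becomes constant. The components of that space are projective, so their stabilizers in the uniformizing groups are finite, and hence trivial by neatness. Thus $L$ is constant at the generic points of $Z$, and the assertions follow.
\end{proof}

\section{A lemma on hermitian forms}
We return to the notation of Section \ref{middle}. The involution $\theta$ acts on $\bT$, and it acts trivially on $\bT/\fm=\bF$. It interchanges the Hecke polynomials at conjugate places of $E$, so $\tr\rho(cgc)=\theta(\tr\rho(g))$. Hence there is a $\theta$-semilinear bijection $C\colon\bW\to\bW$ with
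\[
C\rho(g)C^{-1}=\rho(cgc),\qquad C^2=u\in\bT^\times,\qquad\theta(u)=u.
\]
By Theorem \ref{Galois}(3) and Carayol's theorem, $\bW$ has a perfect bilinear pairing with $(\rho(g)x,\rho(cgc)y)=\ep(g)^{1-2n}(x,y)$. It is symmetric because it is so at every point of the reduced ring $\bT$.

Put $\langle x,y\rangle=(x,Cy)$. This form is perfect and sesquilinear, and $\rho(g)$ multiplies it by $\ep(g)^{1-2n}$. Such a form is unique up to a unit. Therefore there is $\eta\in\bT^\times$, with $\eta\theta(\eta)=1$, such that $\langle y,x\rangle=\eta\,\theta\langle x,y\rangle$. The symmetry of $(\ ,\ )$ gives
\begin{equation}\label{multiplier}
\langle Cx,Cy\rangle=u\,(y,Cx)=u\eta\,\theta\langle x,y\rangle.
\end{equation}
We call a unit of $\bT$ a \emph{coboundary} if it has the form $t/\theta(t)$ with $t\in\bT^\times$.

\begin{lem}\label{sign}
The unit $(-\eta)^{k/2}$ is a coboundary.
\end{lem}

\begin{proof}
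If $ab$ is even, then $k/2$ is even, and $\eta^2=\eta/\theta(\eta)$. Let $ab$ be odd, and suppose that $-\eta$ is not a coboundary. Then the kernel of the $\cO$-linear map $\sigma(t)=t+\eta\theta(t)$ contains no unit. So $\sigma$ induces an isomorphism $\bF\cong\sigma(\bT)/\sigma(\fm)$.

We have $\langle x,y\rangle+\langle y,x\rangle=\sigma\langle x,y\rangle$. Hence $x\mapsto\langle x,x\rangle$ is an additive map $\bW\to\bT/\sigma(\bT)$. It is invariant under $\Gamma'=\ker(\ep|_{\Gamma_E})$. As $\rb|_{\Gamma_E}$ is irreducible of dimension greater than $1$ and $\Gamma_E/\Gamma'$ is abelian, $\bW$ has no nonzero $\Gamma'$-coinvariants. Thus $\langle x,x\rangle\in\sigma(\bT)$ for all $x$.

Let $f(x)\in\bF$ be the class of $\langle x,x\rangle$ modulo $\sigma(\fm)$. Then $f(tx)=t^2f(x)$ for $t\in\bT$, and $f(x+y)-f(x)-f(y)$ is the reduction of $\langle x,y\rangle$. So $f$ is a nonzero quadratic form on $\bW/\fm\bW$. It is $\Gamma_E$-invariant because $\ep\equiv1\pmod2$. This contradicts assumption (4).
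\end{proof}

\section{Proof of Theorem \ref{conjugation}}
Since $d/2$ is even, the Tate twist does not change the action of $c$. So we have to show that $\wH^1(\langle c\rangle,M(\cO))=0$.

Choose a lattice $L_0\subset\xi$, and put $L=L_0\oplus(L_0\circ\theta)$, with $\theta$ exchanging the summands. Take $K_2$ so small that it preserves $L$ and acts trivially on $L/4$. Choose a $\theta$-invariant surjection $L\to\cO/4$, with kernel $L'$. Then, compatibly with $\Gamma$,
\[
M(\cO)/4=M(L)/M(L')=\bV\otimes_{\bT}\ov N,\qquad \ov N=N(L)/N(L').
\]
Here we assume that $M(L)\neq0$, as otherwise there is nothing to prove. Write $N=N(L)$.

\subsection{Complex conjugation}
Conjugation by $c$ and conjugation by $\wedge^kC$ agree on $\bT$ and on $\wedge^k\rho(\Gamma_E)$, because $c\psi(g)c=\psi(cgc)$. So they agree on $\End_{\bT}(\bV)$. Hence
\[
c=\wedge^kC\otimes\tau\quad\text{on }M(L)=\bV\otimes_{\bT}N
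\]
for a $\theta$-semilinear automorphism $\tau$ of $N$ which preserves $N(L')$.

The reduction of $C$ modulo $\fm$ is linear, and it is a scalar multiple of $\rb(c)$ by Schur's lemma. By assumption (3), $\bW$ has a basis of the form $x_1,Cx_1,\dots,x_n,Cx_n$. The map $\wedge^kC$ permutes the lines of $\bV$ spanned by the monomials in this basis. The fixed lines are spanned by the $r$ elements $\bigwedge_{i\in I}(x_i\wedge Cx_i)$ with $|I|=k/2$, and $\wedge^kC$ multiplies each of these elements by $(-u)^{k/2}$. So $s=(-u)^{k/2}\tau$ is an involution of $N$, and
\begin{equation}\label{decomposition}
(M(\cO)/4,\,c)\cong(\ov N,s)^{\oplus r}\oplus(\text{a module induced from the trivial group}).
\end{equation}

\subsection{The choice of an inert prime}
Let $g\in\Gamma_E$ and $\gamma=gc$. Consider the following two conditions.
\begin{itemize}
\item[(a)] $\rb(\gamma)$ has distinct eigenvalues. In characteristic $2$, the same then holds for $\rb(\gamma^2)$.
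\item[(b)] At every point $x\colon\bT\to\ov\bQ_2$, the eigenvalue $1$ of $\ep(g)^{k(2n-1)}\wedge^k\rho_x(\gamma^2)$ has multiplicity exactly $r$.
\end{itemize}
Condition (a) defines a nonempty open set of $g$, by assumption (1) and the choice of $E_0$. Let $A_x$ be the inverse of the matrix of the symmetric pairing on $\rho_x$. Then
\[
\ep(g)^{2n-1}\rho_x(\gamma^2)=B(B^t)^{-1},\qquad B=\rho_x(g)A_x.
\]
Since $k$ is even, (b) says that $Q(1)$ does not vanish at these points $B$. By Lemma \ref{weight}, this holds on a dense open set of $g$. By Chebotarev's theorem, we can choose a place $v$ and a Frobenius element $\gamma=gc$, as in Proposition \ref{basic}, which satisfy (a) and (b).

By (a), $\bW$ has a basis of eigenvectors of $\rho(\gamma^2)$. The reduced characteristic polynomial is palindromic with distinct roots, so $1$ is not a root. We can therefore label and scale the eigenvectors as $w_{\pm1},\dots,w_{\pm n}$, with $\langle w_i,w_{-i}\rangle=1$ for $i>0$. Put
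\[
w_I=\bigwedge_{i\in I}(w_i\wedge w_{-i}),\qquad |I|=k/2.
\]
By Theorem \ref{Galois}(1), the operator $\Delta$ is invertible on $M(L)$, the operator $Q(1)$ is invertible on $M(L)[1/2]$, and $\Phi_k$ acts as $\ep(g)^{k(2n-1)}\wedge^k\rho(\gamma^2)$. Proposition \ref{basic}(1) now shows that
\[
eM(L)=\bigoplus_Iw_I\otimes N,
\]
and likewise for $L'$.

\subsection{Frobenius}
Put $\phi=z(g)^{-1}\gamma$ and $C'=\rho(g)C$. On $M(L)$ we have
\[
\phi=\ep(g)^{k(2n-1)/2}\wedge^kC'\otimes\tau.
\]
The map $C'$ commutes with $\rho(\gamma^2)$, and $\theta$ is trivial modulo $\fm$. So $C'$ preserves each eigenline, say $C'w_j=\beta_jw_j$. Applying \eqref{multiplier} to $w_i$ and $w_{-i}$ gives
\[
\beta_i\,\theta(\beta_{-i})=\ep(g)^{1-2n}u\eta.
\]
Thus $\beta_i\beta_{-i}$ equals $\ep(g)^{1-2n}u\eta$ up to a coboundary. It follows that $\phi$ preserves $w_I\otimes N$, and acts on it as a coboundary times
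\[
(u\eta)^{k/2}\tau=(-\eta)^{k/2}s.
\]
Multiplying $w_I$ by a unit $t$ changes this operator by the factor $\theta(t)/t$. By Lemma \ref{sign}, we may therefore rescale $w_I$ so that $\phi$ acts exactly as $s$. Hence
\begin{equation}\label{comparison}
(eM(L)/eM(L'),\,\phi)\cong(\ov N,s)^{\oplus r}.
\end{equation}

\subsection{Permutation modules}
We claim that $\phi$ commutes with $e$ on $P(L)$. The commutative algebra $\cH_q[\gamma^2]$ acts on $P(L)\otimes\ov\bQ_2$ and is normalized by $\phi$. Let $\Sigma$ be the set of its characters which occur in $eM(L)\otimes\ov\bQ_2$. This set is stable under $\phi$, because $eM(L)$ is. On the generalized eigenspace of a character outside $\Sigma$ we have $e=0$, by Proposition \ref{basic}(2). A character in $\Sigma$ sends $\Delta$ to a $2$-adic unit, $\Phi_k$ to $1$, and $Q(1)$ to a nonzero number. So $Q(\Phi_k)$ is invertible on its generalized eigenspace, and $e=1$ there by Proposition \ref{basic}(1). Thus $e$ is the spectral projector attached to $\Sigma$. As $P(L)$ is torsion-free, the claim follows.

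By the claim, Proposition \ref{basic}(2) and Lemma \ref{components}, the module in \eqref{comparison} is isomorphic to $eP(L)/eP(L')$. This is a $\phi$-equivariant direct summand of $(\cO/4)[\Irr(Z)]$, and $\phi$ permutes $\Irr(Z)$. On the summand we have $\phi^2=1$. After taking invariants under the odd part of the finite cyclic group generated by $\phi$, we may assume that this group has $2$-power order. Its transitive permutation modules over $\cO/4$ are then indecomposable. By the Krull--Schmidt theorem, $(\ov N,s)$ is a direct sum of copies of the trivial module $\cO/4$ and of the regular module of the group of order $2$.

By \eqref{decomposition}, $M(\cO)/4$ is therefore the sum of an induced module and of copies of $\cO/4$ with trivial action. For both kinds of summand, reduction modulo $2$ is zero on $\wH^1$. So the composite
\[
\wH^1(\langle c\rangle,M(\cO))\to\wH^1(\langle c\rangle,M(\cO)/4)\to\wH^1(\langle c\rangle,M(\cO)/2)
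\]
is zero. It is also injective, because $M(\cO)$ is torsion-free and Tate cohomology is killed by $2$. This proves Theorem \ref{conjugation}.\qed

\section{Proof of Theorem \ref{main}}\label{end}
Let $U'\subset U$ be an open normal subgroup. Then $X_{U'}\to X_U$ is a covering with group $U/U'$, so $R\Gamma(X_U,\bF_2)$ is both the derived invariants and the derived coinvariants of $R\Gamma(X_{U'},\bF_2)$. Hence the theorem for $U'$ implies the theorem for $U$. Omitting finitely many places from $\cH_H$ only enlarges the localization. We may therefore assume that $U=K\cap H(\bA_{F,f})$, with $K$ as in Theorem \ref{conjugation}.

Fix a lattice $L$ in an irreducible algebraic representation of $\Res_{F/\bQ}H$ with regular highest weight. We may also assume that $U$ preserves $L$ and acts trivially on $L\otimes_{\cO}\bF$. By Theorem \ref{conjugation} and Lemma \ref{Smith}, $H^i(X_U,L\otimes\bF)_{\fn}$ vanishes for odd $i$. So $H^*(X_U,L)_{\fn}$ is torsion-free, and for all $i$
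\[
H^i(X_U,L)_{\fn}\otimes\bF\cong H^i(X_U,\bF)_{\fn}\otimes L.
\]
The real group has a compact Cartan subgroup, $X_U$ is compact, and the weight is regular. Hence $H^i(X_U,L[1/2])$ vanishes for $i\neq2ab$; see \cite{BW,LS}. This proves Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{torsion free}]
Choose a normal subgroup $U'\subset U$ which acts trivially on $L/2$. The argument with invariants and coinvariants shows that $H^*(X_U,L/2)_{\fn}$ lies in degree $2ab$. This gives the assertions on $L$. The completed homology at $\fn$ is computed by a perfect complex over the local ring $\bZ_2[[U_2]]$. The reduction of this complex to $\bF_2$ has homology in the single degree $2ab$, so its minimal model is a free module in that degree.
\end{proof}

\begin{thebibliography}{BLGGT}

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

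\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Completed cohomology---a survey}, in: Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CS17]{CS17} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[CS24]{CS24} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

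\bibitem[Car]{Car} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).

\bibitem[Che]{Chen} J. G. Chen, \emph{The $\mathbb F_p$-Singer conjecture for hyperbolic manifolds}, arXiv:2612.35185.

\bibitem[CH]{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459, 2024 version.

\bibitem[Gue]{Gue} L. Guerberoff, \emph{Complex conjugation and Shimura varieties}, Algebra Number Theory 11 (2017).

\bibitem[Ham]{Ham} P. Hamacher, \emph{The geometry of Newton strata in the reduction modulo $p$ of Shimura varieties of PEL type}, Duke Math. J. 164 (2015).

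\bibitem[HL]{HL} L. Hamann and S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.

\bibitem[Kos1]{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem[Kos2]{Kos2} T. Koshikawa, \emph{Eichler--Shimura relations for local Shimura varieties}, arXiv:2106.10603.

\bibitem[Kot]{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[LS]{LS} J.-S. Li and J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).

\bibitem[Nek]{Nek} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

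\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Shi]{Shin} S. W. Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W. Goldring, Compos. Math. 150 (2014).

\bibitem[Tho]{Tho} J. Thorne, \emph{A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. 285 (2017).

\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[XZ]{XZ} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\bibitem[YZ]{YZ} X. Yang and X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\bibitem[Zha]{Zha} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

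\end{thebibliography}

\end{document}
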